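\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IE}{\mathbb E}
\newcommand{\IN}{\mathbb N}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}
\newcommand{\IK}{\mathbb K}
\newcommand{\IS}{\mathbb S}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\CW}{\mathcal W}
\newcommand{\drm}{\mathrm d}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
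\newtheorem*{remark}{Remark}

\title{\bfseries The energy-critical wave equation with white noise potential in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the defocusing quintic wave equation with a white noise potential is almost surely globally well-posed for all data of finite energy on $\IT^3$, and has a unique global solution for all data of locally finite energy on $\IR^3$. The main step is that the half-wave groups of the Anderson Hamiltonian and of the Laplacian differ by $O(|t|^\beta)$ in operator norm for every $\beta<\frac12$. This yields the Euclidean Strichartz inequalities without any loss.
\end{abstract}

{\footnotesize\textbf{MSC 2020 --} 35L71; 35J10; 60H25; 60B20}

\tableofcontents

\section*{Introduction}

The Anderson Hamiltonian is the Schrödinger operator
$$
H=-\Delta+\xi
$$
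whose potential $\xi$ is a spatial white noise. In dimension $d$ the noise has regularity just below $-\frac d2$, and for $d\in\{2,3\}$ the operator only exists after an infinite renormalisation. Its construction became possible with the regularity structures of Hairer \cite{Hai} and the paracontrolled calculus of Gubinelli, Imkeller and Perkowski \cite{GIP}. It is due to Allez and Chouk \cite{AC} on $\IT^2$, and to Gubinelli, Ugurcan and Zachhuber \cite{GUZ} and Labbé \cite{Lab} in dimension three. Mouzard and Ouhabaz \cite{MO} gave an approach through the quadratic form.

\medskip

The study of dispersive equations with this potential started with Debussche and Weber \cite{DW}. In dimension two, Tzvetkov and Visciglia \cite{TV} solved the defocusing Schrödinger equation for general powers, and Mouzard and Zachhuber \cite{MZ} proved Strichartz inequalities with a loss of derivatives for the Schrödinger and wave equations on compact surfaces. In dimension three, De Vecchi, Ji and Zachhuber \cite{DJZ} obtained Strichartz inequalities with a loss for the Schrödinger group and solved Hartree equations; see \cite{MZ2} for Schrödinger equations on the full space. The three-dimensional wave equation with cubic nonlinearity was solved globally in \cite{GUZ} on $\IT^3$ and by Zachhuber \cite{Zac} on $\IR^3$. These results on waves rest on Sobolev-type inequalities, which do not reach the quintic power in the energy space.

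\medskip

The quintic power is the energy-critical one. Without potential, its global theory is due to Struwe \cite{Str}, Grillakis \cite{Gri} and Shatah and Struwe \cite{SS}, with uniform space-time bounds by Bahouri and Gérard \cite{BG}. Random data and additive noise were treated by Oh and Pocovnicu \cite{OP} and by Brun, Li and Liu \cite{BLL}; in both cases the linear propagator is the usual one. For a white noise potential even local well-posedness in the energy space was, to our knowledge, open. The obstacle is that a critical problem tolerates no loss in the Strichartz inequalities, not even a logarithmic one.

\medskip

This paper settles the problem. We show in Theorem \ref{thm:GWP} that, on a single event of probability one, the equation
\begin{equation}\label{eq:NLW}
\partial_t^2u+Hu+u^5=0,\qquad(u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{equation}
is globally well-posed on $\IT^3$ for all real data of finite energy. As in \cite{SS}, uniqueness holds among solutions which belong to $L^5_tL^{10}_x$ locally in time. Theorem \ref{thm:R3} extends existence and uniqueness to $\IR^3$, with no condition on the data at infinity. Both follow from a linear result, Theorem \ref{thm:group}. For a large constant $\mu$ and every $\beta\in(0,\frac12)$, one has almost surely
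\begin{equation}\label{eq:intro}
\big\|e^{it\sqrt{H+\mu}}-e^{it\sqrt{-\Delta+\mu}}\big\|_{L^2\to L^2}\lesssim|t|^\beta .
\end{equation}
There is no frequency cut-off in this estimate, although the two generators have different domains. It implies in Theorem \ref{thm:Str} that $H$ satisfies the wave Strichartz inequalities of the Laplacian for all finite admissible exponents. Moreover the two propagators are close in Strichartz norms on short intervals. We can therefore use the deterministic critical theory as a black box, in the way Tao, Visan and Zhang \cite{TVZ} treat subcritical perturbations of the nonlinearity.

\medskip

Our starting point is the idea of Mouzard and Zachhuber \cite{MZ}. After conjugation by a map built from the noise, $H$ is a lower order perturbation of the Laplacian, so that the free evolution can be used on short time intervals and the pieces summed. In dimension three the perturbation has order just above $\frac32$, see \cite{DJZ}. For waves of frequency $N$, this only allows intervals of length about $N^{-1/2}$. We reach intervals of length independent of $N$ by using that the perturbation is random. Heuristically, it couples about $N^2$ modes in a spherical shell of unit width, and square-root cancellation makes it act with size $N$ instead of $N^{3/2}$. A wave is then scattered in a time of order one, whatever its frequency.

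\medskip

Cancellations of this kind were exploited by Bourgain \cite{Bou}; see Cuenin, Merz and Stefanescu \cite{CMS} for manifolds. The closest result to \eqref{eq:intro} is by Black, Drogin and Hernández \cite{BDH}. They use the noncommutative Khintchine inequality to compare a weakly disordered Schrödinger group with the free one, up to times slightly shorter than the scattering time. Here the scattering time itself has to be reached, and the logarithms of this inequality have to be removed. We do so with the intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}. It replaces the Gaussian variables by free semicircular ones, for which the resolvent factorises explicitly.

\bigskip

\noindent\textbf{Organisation of the paper.} \textit{The first section} collects the results we use on the flat wave equation, on Gaussian matrices and on the Anderson Hamiltonian, and introduces the conjugation. \textit{The second section} compares the resolvents of $H$ and $-\Delta$ at high energy. \textit{The third section} deduces \eqref{eq:intro} and the Strichartz inequalities. \textit{The last section} solves the nonlinear equation on the torus and on the full space.

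\section{Preliminaries}

We write $\IT^3=\IR^3/\IZ^3$ and $L=-\Delta$. Frequencies $k,n$ belong to $2\pi\IZ^3$, and the symbol of a Fourier multiplier $a$ is denoted by $a_k$. The Sobolev and Hölder-Besov spaces are $\CH^s$ and $\CC^s$. A norm without index is a Hilbert space norm or the associated operator norm. Implicit constants may depend on the exponents. In pathwise estimates they may also depend on the realisation of the noise.

\subsection{The wave equation on the flat torus}

We call $(p,q,s)$ admissible if
$$
p,q\in(2,\infty),\qquad\frac1p+\frac1q\le\frac12,\qquad s=\frac32-\frac3q-\frac1p .
$$
Then $0<s<\frac32$. The triple needed for \eqref{eq:NLW} is $(5,10,1)$. The following inequalities are classical, see \cite{GV,Kap}.

\begin{theorem}\label{thm:flatStr}
Let $\mu>0$ and $B=\sqrt{L+\mu}$. For any admissible triple,
$$
\|B^{-s}e^{itB}f\|_{L^p([0,1],L^q)}\lesssim\|f\|_{L^2}.
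$$
\end{theorem}

The next result is proved on $\IR^3$ in \cite{SS,BG}. It passes to the torus by cutting off the periodic data outside a large ball and using finite speed of propagation.

\begin{theorem}\label{thm:flatNLW}
For any $\rho>0$ there is $K(\rho)<\infty$ with the following property. For real data of norm at most $\rho$ in $\CH^1\times L^2$, the equation $\partial_t^2v+Lv+v^5=0$ has a finite energy mild solution on $[0,1]$ with
$$
\|v\|_{L^5([0,1],L^{10})}\le K(\rho).
$$
\end{theorem}

\subsection{Basics on Gaussian matrices}

Consider a finite sum $M=M_0+\sum_{j\ge1}g_jM_j$ with deterministic $d\times d$ matrices $M_j$ and independent standard real Gaussian variables $g_j$. Set
$$
\sigma(M)^2:=\max\Big(\Big\|\sum_{j\ge1}M_j^*M_j\Big\|,\Big\|\sum_{j\ge1}M_jM_j^*\Big\|\Big),\qquad v(M):=\sup_{\sum|c_j|^2=1}\Big\|\sum_{j\ge1}c_jM_j\Big\|_{\rm HS}.
$$
The noncommutative Khintchine inequality \cite[Section 9.8]{Pis} implies, for $r\ge2$,
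\begin{equation}\label{eq:NCK}
\IE\big[\|M-M_0\|^r\big]^{\frac1r}\le C_r\,d^{\frac1r}\sigma(M).
\end{equation}
Let $\ell_j$ be the creation operators on the full Fock space, so that $\ell_i^*\ell_j=\delta_{ij}$. The operators $\ell_j+\ell_j^*$ form a free semicircular family, and the free model of $M$ is
$$
M_\fr:=M_0\otimes1+\sum_{j\ge1}M_j\otimes(\ell_j+\ell_j^*).
$$
We omit the factor $\otimes1$ from now on. The relations $\ell_i^*\ell_j=\delta_{ij}$ give
\begin{equation}\label{eq:freeNCK}
\|M_\fr-M_0\|\le2\sigma(M).
\end{equation}
We use the following result from \cite[Section 2.1]{BBH}, where we have bounded the parameter $\sigma_*$ of that paper by $v$.

\begin{theorem}\label{thm:BBH}
There is a universal constant $C$ such that, if all the $M_j$ are self-adjoint and $t\ge0$, then with probability at least $1-e^{-t^2}$ every eigenvalue of $M$ is within
$$
C\big(v(M)^{\frac12}\sigma(M)^{\frac12}(\log d)^{\frac34}+v(M)t\big)
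$$
of the spectrum of $M_\fr$.
\end{theorem}

Let $(f_j)$ be the orthonormal basis of $L^2$ formed by $1$, $\sqrt2\cos(k\cdot x)$ and $\sqrt2\sin(k\cdot x)$. The white noise is $\xi=\sum_jg_jf_j$. If an operator $a$ has a trigonometric polynomial $a(x,y)$ as kernel, a computation of matrix elements in the Fourier basis shows that
\begin{equation}\label{eq:cov}
\sum_jf_j\,a\,f_j\ \text{ is the multiplication by }a(x,x).
\end{equation}
For a Fourier multiplier, this function is the constant $\tr a$.

\subsection{The Anderson Hamiltonian and its conjugation}

Fix a smooth radial function $\chi:\IR^3\to[0,1]$ with compact support and equal to $1$ near the origin. Let $\xi_\varepsilon=\chi(\varepsilon D)\xi$ and
$$
X_1^\varepsilon:=-L^{-1}\xi_\varepsilon,\qquad X_2^\varepsilon:=L^{-1}|\nabla X_1^\varepsilon|^2,
$$
where $L^{-1}$ vanishes on constants. All we need from the construction of $H$ is the following, see \cite[Section 2.2]{GUZ} and also \cite[Section 3]{MO}.

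\begin{theorem}\label{thm:H}
There are constants $c_\varepsilon$ such that, along a sequence $\varepsilon\to0$, the following holds almost surely for every $\kappa>0$.
\begin{itemize}
\item The operators $L+\xi_\varepsilon+c_\varepsilon$ are uniformly bounded below and converge in the norm resolvent sense to a self-adjoint operator $H$.
\item The pair $(X_1^\varepsilon,X_2^\varepsilon)$ converges to a limit $(X_1,X_2)$ in $\CC^{\frac12-\kappa}\times\CC^{1-\kappa}$.
\item With $Y=X_1+X_2$, the form domain of $H$ is $\CQ=e^Y\CH^1$. There is $Z\in\CC^{-\frac12-\kappa}$ such that, for real $v,v'\in\CH^1$,
$$
\langle e^Yv,He^Yv'\rangle=\int e^{2Y}\nabla v\cdot\nabla v'+\langle Z,vv'\rangle.
$$
\end{itemize}
\end{theorem}

In \cite{GUZ} the exponent is $Y+X_3$ with $X_3\in\CC^{\frac32-\kappa}$. The two formulations are equivalent: if $\widetilde Z$ is the distribution associated with $Y+X_3$, then $Z=e^{-2X_3}\widetilde Z+e^{2Y}|\nabla X_3|^2+\operatorname{div}(e^{2Y}\nabla X_3)$. Note that $\CQ$ embeds in $L^6$ and is stable under multiplication by smooth functions.

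\medskip

The conjugating map in \cite{MZ} is paracontrolled and truncated at a fixed frequency. We use the exponential transform of Hairer and Labbé \cite{HL}, truncated at the frequency $N\ge1$ under study, and we insert a complex coupling constant $\theta$. Let
$$
Y_\theta:=\theta X_1+\theta^2X_2,\qquad l_\theta:=\chi(D/N)Y_\theta,\qquad h_\theta:=Y_\theta-l_\theta.
$$
Equip the Sobolev space $\CW^{1,r}$ with the norm $\|v\|_{1,r}=\|v\|_{L^r}+N^{-1}\|\nabla v\|_{L^r}$. Let $\CW^{-1,r}$ be the dual of $\CW^{1,r'}$ for the bilinear pairing, with norm $\|\cdot\|_{-1,r}$. For $|z|\le2N^2$, define $T_\theta:\CW^{1,r}\to\CW^{-1,r}$ by
$$
(T_\theta v)(v'):=\int e^{2h_\theta}\big[(\nabla v-v\nabla l_\theta)\cdot(\nabla v'-v'\nabla l_\theta)-zvv'\big]+\theta^3\langle Z,e^{-2l_1}vv'\rangle.
$$
This is an entire function of $\theta$. By Theorem \ref{thm:H}, we have in the sense of forms
$$
T_0=L-z\qquad\text{and}\qquad T_1=e^{h_1}(H-z)e^{h_1}.
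$$

\begin{lemma}\label{lem:conj}
Let $\kappa\in(0,\frac1{10})$ and $r\in[2,3]$. For $|\theta|\le N^{\frac12-2\kappa}$, we have
$$
\|h_\theta\|_{L^\infty}+N^{-2}\|T_\theta-T_0\|_{\CW^{1,r}\to\CW^{-1,r}}\lesssim|\theta|N^{-\frac12+\kappa}\le N^{-\kappa}.
$$
\end{lemma}

\begin{proof}
The regularity of $X_1$ and $X_2$ gives
$$
\|h_\theta\|_{L^\infty}+N^{-1}\|\nabla l_\theta\|_{L^\infty}\lesssim|\theta|N^{-\frac12+\kappa}+|\theta|^2N^{-1+\kappa}\lesssim|\theta|N^{-\frac12+\kappa}.
$$
With Hölder's inequality, this controls the integral in $T_\theta-T_0$. For the last term, a Littlewood-Paley decomposition gives
$$
|\langle Z,f\rangle|\lesssim\sum_{j\ge0}2^{j(\frac12+\kappa)}\min(1,2^{-j}N)\|f\|_{1,1}\lesssim N^{\frac12+\kappa}\|f\|_{1,1}.
$$
It remains to observe that $\|e^{-2l_1}vv'\|_{1,1}\lesssim\|v\|_{1,r}\|v'\|_{1,r'}$ and $|\theta|^3\le|\theta|N$.
\end{proof}

A first consequence is that negative powers of $H$ and $L$ agree up to a more integrable term.

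\begin{proposition}\label{prop:powers}
There is a random $\mu\ge1$ with $H+\mu\ge1$ such that the operators
$$
A:=\sqrt{H+\mu}\qquad\text{and}\qquad B:=\sqrt{L+\mu}
$$
have the following property. For every admissible $(p,q,s)$, the difference $A^{-s}-B^{-s}$ is bounded from $L^2$ to $L^q$.
\end{proposition}

\begin{proof}
Take $z=-N^2$. By the Mikhlin theorem, $T_0^{-1}:\CW^{-1,r}\to\CW^{1,r}$ has norm $O(N^{-2})$, uniformly for $r\in[2,3]$. By Lemma \ref{lem:conj} we can choose $\mu$ so large that, for $N^2\ge\mu$, the same holds for $T_1^{-1}$. Then $T_1^{-1}-T_0^{-1}$ has norm $O(N^{-\frac52+\kappa})$ for every $\kappa>0$. With $r=\min(q,3)$, the Sobolev inequalities read
$$
\|f\|_{-1,r}\lesssim N^{\frac32-\frac3r}\|f\|_{L^2},\qquad\|v\|_{L^q}\lesssim N^{\frac3r-\frac3q}\|v\|_{1,r}.
$$
Since $(H+N^2)^{-1}=e^{h_1}T_1^{-1}e^{h_1}$ and $\|e^{h_1}-1\|_{L^\infty}\lesssim N^{-\frac12+\kappa}$, we obtain
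$$
\|(H+N^2)^{-1}-(L+N^2)^{-1}\|_{L^2\to L^q}\lesssim N^{-1-\frac3q+\kappa}.
$$
Insert this, with $N^2=\mu+\nu^2$, in the formula $A^{-s}=C_s\int_0^\infty\nu^{1-s}(A^2+\nu^2)^{-1}\drm\nu$ and its analogue for $B$. The integral converges for small $\kappa$ because $s<2$ and $s+\frac3q=\frac32-\frac1p>1$.
\end{proof}

The constant $\mu$ and the operators $A$ and $B$ are fixed from now on, and $\CQ$ carries the norm $\|Au\|$.

\section{Resolvent estimates at high energy}

Throughout this section the spectral parameter belongs to the countable set
$$
\Lambda:=\{z=E+i\eta\ ;\ E,\eta\in\IN,\ E\ge4,\ \sqrt E\le\eta\le E\},
$$
and $N:=\sqrt E$. Our goal is the following estimate. Its constant does not grow with $N$ when $\eta/N$ stays bounded, and this is what the critical problem requires.

\begin{theorem}\label{thm:res}
Almost surely, for every $\beta\in(0,\frac12)$ and uniformly in $z\in\Lambda$,
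$$
\|(H-z)^{-1}-(L-z)^{-1}\|\lesssim\frac1\eta\Big(\frac N\eta\Big)^\beta.
$$
\end{theorem}

The left-hand side is at most $2/\eta$, so we may assume that $N$ is larger than a random constant. We write $a\prec b$ if almost surely $a\lesssim N^\kappa b$ for every $\kappa>0$, uniformly in $z\in\Lambda$ with $N$ large. By Markov's inequality and the Borel-Cantelli lemma, this holds if $b$ is deterministic and $\|a\|_{L^r(\Omega)}\le C_rN^{C/r}b$ for all large $r$.

\subsection{Reduction to a Gaussian matrix}

Let $P$ be the projection on the frequencies $|k|\le2N$. Its range $\CE$ has dimension $O(N^3)$, and operators on $\CE$ are extended by zero when needed. With $\tau:=N^{\frac{11}{10}}$, consider the Fourier multipliers
$$
m:=P(L-z)^{-1},\qquad R:=(1-P)(L-z)^{-1},\qquad S:=P\,\big|L-E-i\max(\eta,\tau)\big|^{-\frac12},
$$
and the constant
$$
c_z:=\sum_{k\ne0}\big(|k|^{-2}-R_k\big).
$$

\begin{lemma}\label{lem:sums}
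For $n\neq0$, we have
$$
\tr S^2\lesssim N\log N,\qquad\tr|m|^2\lesssim\frac N\eta,\qquad\sum_kS_k^2S_{k+n}^2\lesssim\frac{(\log N)^2}{|n|},\qquad|c_z|+|\tr m-c_z|\lesssim N.
$$
\end{lemma}

\begin{proof}
We have $S_k^2\le|m_k|\lesssim(\eta+N||k|-N|)^{-1}$. Since $\eta\ge N$, this majorant varies by a bounded factor on each lattice cell, and the sums may be replaced by integrals over $|x|\lesssim N$. The first two bounds follow in polar coordinates. For the third, use the variables $r_1=|x|$ and $r_2=|x+n|$, in which the volume element is $2\pi|n|^{-1}r_1r_2\drm r_1\drm r_2$. The sum is then bounded by a multiple of
$$
\frac1{N^2|n|}\Big(\int_0^{CN}\frac{r\,\drm r}{1+|r-N|}\Big)^2\lesssim\frac{(\log N)^2}{|n|}.
$$
For $|k|>2N$ we have $||k|^{-2}-R_k|\lesssim N^2|k|^{-4}$, hence $|c_z|\lesssim N$. Finally, up to a bounded term, $\tr m-c_z$ is equal to
$$
\sum_k\Big(\frac1{|k|^2-z}-\frac1{|k|^2+1}\Big)=\frac{i\sqrt z+1}{4\pi}+\sum_{y\in\IZ^3\setminus\{0\}}\frac{e^{i\sqrt z|y|}-e^{-|y|}}{4\pi|y|},
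$$
by the Poisson summation formula. The last sum is bounded since $\operatorname{Im}\sqrt z\ge\frac13$.
\end{proof}

Eliminating the high frequencies will produce the matrix
$$
\Xi:=\lim_{\varepsilon\to0}\big(P\xi_\varepsilon R\xi_\varepsilon P-\IE[P\xi_\varepsilon R\xi_\varepsilon P]\big).
$$
Its entries converge in $L^2(\Omega)$ because $\sum_k|R_k|^2\lesssim N^{-1}$. We estimate it by decoupling and a conditional use of \eqref{eq:NCK}, a method which goes back to Haagerup and Pisier \cite{HP}.

\begin{lemma}\label{lem:chaos}
We have
$$
\sigma(S\xi S)^2\lesssim\frac{N\log N}{\max(\eta,\tau)},\qquad\|S\xi S\|\prec\Big(\frac N{\max(\eta,\tau)}\Big)^{\frac12},\qquad\|S\Xi S\|\prec N^{-\frac12}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:cov}, $\sum_j(Sf_jS)^2=(\tr S^2)S^2$. This gives the first bound, and the second follows from \eqref{eq:NCK}.

For the third, let $\xi'$ be an independent copy of $\xi$ and set $\Phi(\xi,\xi')=S\xi_\varepsilon R\xi'_\varepsilon S$. The centred version of $\Phi(\xi,\xi)$ is the conditional expectation given $\xi$ of
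$$
\Phi(\xi,\xi)-\Phi(\xi',\xi')=\Phi(\zeta,\zeta')+\Phi(\zeta',\zeta),\qquad\zeta=\frac{\xi+\xi'}{\sqrt2},\quad\zeta'=\frac{\xi-\xi'}{\sqrt2}.
$$
Here $\zeta$ and $\zeta'$ are independent white noises. By Jensen's inequality and Fatou's lemma, it suffices to bound the moments of $\|\Phi(\xi,\xi')\|$ uniformly in $\varepsilon$.

Let $U=R\xi'_\varepsilon S$ and $b(x)=(UU^*)(x,x)=\|U^*\delta_x\|^2$. Given $\xi'$, the matrix $\Phi(\xi,\xi')=S\xi_\varepsilon U$ is Gaussian. By \eqref{eq:cov} and $\|S\|^2\le N^{-1}$, its parameter $\sigma$ satisfies
\begin{equation}\label{eq:sigma}
\sigma^2\le(\tr S^2)\|U\|^2+\|SbS\|\lesssim(\log N)\|R\xi_\varepsilon'P\|^2+N^{-1}\|PbP\|.
\end{equation}
Let $r\ge12$, and denote by $\xi'_{\varepsilon,K}$ the part of $\xi'_\varepsilon$ with frequencies at most $4K$. A dyadic decomposition of $R$ gives
$$
\|R\xi_\varepsilon'P\|\lesssim\sum_{K=2^jN,\ j\ge1}K^{-2}\|\xi'_{\varepsilon,K}\|_{L^\infty}.
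$$
The variable $\xi'_{\varepsilon,K}(x)$ is Gaussian with variance $O(K^3)$. By Bernstein's inequality from $L^r$ to $L^\infty$, the sum therefore has norm $O(N^{-\frac12+\frac3r})$ in $L^r(\Omega)$.

Next, $U^*\delta_x$ is a centred Gaussian vector and \eqref{eq:cov} gives
$$
\IE\,b(x)\le(\tr S^2)\sum_k|R_k|^2\lesssim\log N.
$$
Hence $\IE[b(x)^r]\lesssim(\log N)^r$. The inequalities of Hölder and Bernstein give $\|PbP\|\lesssim N^{\frac3r}\|b\|_{L^r}$. It now follows from \eqref{eq:sigma} that $\|\sigma\|_{L^r(\Omega)}\lesssim N^{-\frac12+\frac4r}$, and we conclude with \eqref{eq:NCK}.
\end{proof}

We now compress the resolvent to $\CE$ by means of a Grushin problem, see \cite{SZ}. Analyticity in the coupling constant spares us from identifying any term beyond the second order.

\begin{proposition}\label{prop:red}
For large $N$, the operator $P(H-z)^{-1}P$ has an inverse $F$ on $\CE$, and
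\begin{align}
\|(H-z)^{-1}-F^{-1}-R\|&\prec N^{-\frac12}\eta^{-1},\label{eq:red1}\\
\|F-P(L-z+c_z+\xi)P+\Xi\|&\prec N^{\frac12}.\label{eq:red2}
\end{align}
\end{proposition}

\begin{proof}
Consider
$$
\CG_\theta:\CW^{1,2}\times\CE\to\CW^{-1,2}\times\CE,\qquad\CG_\theta(v,\psi):=\big(T_\theta v-e^{h_\theta}\psi,\ P(e^{h_\theta}v)\big),
$$
with the norm $\|v\|_{1,2}+N^{-2}\|\psi\|$ on the source and $N^{-2}\|f\|_{-1,2}+\|\phi\|$ on the target. The inverse
$$
\CG_0^{-1}(f,\phi)=\big(\phi+Rf,\ (L-z)\phi-Pf\big)
$$
is bounded uniformly in $z$. Fix a small $\kappa>0$. By Lemma \ref{lem:conj}, for large $N$ the inverse $\CG_\theta^{-1}$ is analytic and uniformly bounded on the disc $|\theta|\le N^{\frac12-2\kappa}$, and $\|\CG_1^{-1}-\CG_0^{-1}\|\lesssim N^{-\frac12+\kappa}$.

For $f\in L^2$ and $\phi\in\CE$, let $(v,\psi)=\CG_\theta^{-1}(e^{h_\theta}f,\phi)$ and $u=e^{h_\theta}v$. We define four operators by writing
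$$
u=\Gamma_\theta\phi+R^\theta f,\qquad\psi=F_\theta\phi-\Gamma_\theta'f.
$$
In $L^2$ operator norms, the previous bounds give
\begin{equation}\label{eq:blocks}
\|F_\theta\|\lesssim N^2,\qquad\|\Gamma_1-P\|+\|\Gamma'_1-P\|+N^2\|R^1-R\|\lesssim N^{-\frac12+\kappa}.
\end{equation}
For $\theta=1$, the system says that $u$ belongs to the domain of $H$, with $(H-z)u=f+\psi$ and $Pu=\phi$. Taking $f=0$ shows that $F:=F_1$ is the inverse of $P(H-z)^{-1}P$, so that $\|F^{-1}\|\le\eta^{-1}$. Taking $\phi=F^{-1}\Gamma_1'f$ gives $\psi=0$, hence
$$
(H-z)^{-1}=\Gamma_1F^{-1}\Gamma_1'+R^1.
$$
With \eqref{eq:blocks} and $\eta\le N^2$, this proves \eqref{eq:red1}.

\medskip

Let $F^{(j)}$ be the Taylor coefficients of $F_\theta$ at $0$. Cauchy's estimates give
$$
\|F-F^{(0)}-F^{(1)}-F^{(2)}\|\lesssim N^2N^{-3(\frac12-2\kappa)}=N^{\frac12+6\kappa}.
$$
For fixed $z$, these three coefficients do not involve $Z$ and are continuous functions of $(X_1,X_2)\in L^\infty\times L^\infty$. We may thus compute them with $(X_1^\varepsilon,X_2^\varepsilon,0)$ in place of $(X_1,X_2,Z)$ and pass to the limit. For these smooth data and $f=0$, the system is
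$$
(L-z+\Delta Y_\theta+\nabla Y_\theta\cdot\nabla Y_\theta)u=\psi\in\CE,\qquad Pu=\phi.
$$
With $\xi_0=\langle\xi,1\rangle$ and $a_\varepsilon=\int|\nabla X_1^\varepsilon|^2$, the potential is $\theta(\xi_\varepsilon-\xi_0)+\theta^2a_\varepsilon+O(\theta^3)$. Applying $1-P$ gives $u=\phi-\theta R\xi_\varepsilon\phi+O(\theta^2)$. Applying $P$ then gives
$$
\psi=(L-z)\phi+\theta P(\xi_\varepsilon-\xi_0)\phi+\theta^2(a_\varepsilon-P\xi_\varepsilon R\xi_\varepsilon)\phi+O(\theta^3).
$$
Since $\sum_{k\ne0}|k|^{-4}<\infty$, the variable $a_\varepsilon-\IE a_\varepsilon$ converges in $L^2(\Omega)$ to some $a$, which does not depend on $z$. The expectation of $a_\varepsilon-P\xi_\varepsilon R\xi_\varepsilon P$ is the multiplier on $\CE$ whose symbol at $n$ is
$$
\sum_{k\ne0}\frac{\chi^2(\varepsilon k)}{|k|^2}-\sum_k\frac{\chi^2(\varepsilon(k-n))+\chi^2(\varepsilon(k+n))}2R_k,
$$
where we used that $R_k$ is even. For fixed $z$, the last fraction is $\chi^2(\varepsilon k)+O(\varepsilon^2)$ and vanishes unless $|k|\lesssim\varepsilon^{-1}$. The symbol therefore tends to $c_z$. We conclude that
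$$
F^{(0)}+F^{(1)}+F^{(2)}=P(L-z+c_z+\xi)P-\Xi+(a-\xi_0)P,
$$
and \eqref{eq:red2} follows.
\end{proof}

\subsection{Comparison with the free model}

Let $\sa:=\sum_jPf_jP\otimes\ell_j$, which is a finite sum. The free model of $P(L-z+c_z+\xi)P$ is
$$
F_\fr:=L-z+c_z+\sa+\sa^*,
$$
acting on the tensor product of $\CE$ with the Fock space. We invert it by a factorisation of the kind used by Lehner \cite{Leh}. It involves $\tr|m|^2$ and $\tr m-c_z$, but not $\tr|m|$, and so no logarithm appears. We write
$$
\delta:=(N/\eta)^{\frac12}.
$$

\begin{lemma}\label{lem:free}
There are deterministic constants $\delta_0,C_1>0$ such that, if $\delta\le\delta_0$, then $F_\fr$ is invertible and
$$
\|F_\fr^{-1}-m\|\le C_1\delta\eta^{-1}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:cov} and $\ell_i^*\ell_j=\delta_{ij}$, we have $\sa^*b\,\sa=\tr b$ for every Fourier multiplier $b$ on $\CE$. Hence
$$
F_\fr=(1+\sa^*m)(L-z)(1+m\sa)+(c_z-\tr m),\qquad\|m\sa\|^2=\|\sa^*m\|^2=\tr|m|^2\lesssim\delta^2.
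$$
For small $\delta$, the product is invertible with inverse
$$
(1+m\sa)^{-1}m(1+\sa^*m)^{-1}=m+O(\delta\eta^{-1}).
$$
By Lemma \ref{lem:sums} the remaining scalar is $O(N)=O(\delta^2\eta)$. It changes the inverse by $O(\delta^2\eta^{-1})$.
\end{proof}

To transfer this bound to $F$, we express it as a spectral gap for a matrix which is affine in the noise, following the linearisation method of Haagerup and Thorbjørnsen \cite{HT}.

\begin{proof}[Proof of Theorem \ref{thm:res}]
We have $(L-z)^{-1}=m+R$ and $\delta\ge N^{-\frac12}$. By \eqref{eq:red1}, it is enough to prove
$$
\nu_*:=\eta\|F^{-1}-m\|\lesssim\delta^{2\beta}.
$$
Since $\nu_*\le2$, we may assume $\delta\le\delta_0$.

\medskip

\noindent\textit{Step 1: the range $\eta\ge\tau$.} Here $S(L-z)S$ is unitary on $\CE$. By \eqref{eq:red2} and Lemmas \ref{lem:sums} and \ref{lem:chaos},
$$
\|S(F-(L-z))S\|\prec\delta\le N^{-\frac1{20}}.
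$$
A Neumann series and $\|S\|^2\le\eta^{-1}$ give $\nu_*\prec\delta$. This suffices, because $N^\kappa\le\delta^{-20\kappa}$.

\medskip

\noindent\textit{Step 2: linearisation.} From now on $\eta<\tau$. For an operator $V$ and $\nu\in\IR$, set
$$
\mathbb F(V):=\begin{pmatrix}0&V\\V^*&0\end{pmatrix},\qquad\mathbb M:=\begin{pmatrix}0&m^*\\m&0\end{pmatrix},\qquad\IK_\nu(V):=\begin{pmatrix}\mathbb F(V)&\eta\\\eta&\eta^2\mathbb M+\eta\nu\end{pmatrix}.
$$
If $V$ is invertible, the Schur complement of the upper left block of $\IK_\nu(V)$ is
\begin{equation}\label{eq:schur}
\eta\big(\nu-\eta(\mathbb F(V)^{-1}-\mathbb M)\big).
\end{equation}
The largest eigenvalue of $\mathbb F(F)^{-1}-\mathbb M$ is $\|F^{-1}-m\|$. Thus $\IK_{\nu_*}(F)$ is singular. We shall prove that almost surely, for large $N$, the matrix $\IK_\nu(F)$ is invertible whenever $2C_1\delta\le\nu\le2$. This gives $\nu_*<2C_1\delta$ and ends the proof.

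\medskip

\noindent\textit{Step 3: a gap for the free model.} Let $2C_1\delta\le\nu\le3$ and $\IK:=\IK_\nu(F_\fr)$. By Lemma \ref{lem:free}, $\mathbb F(F_\fr)$ has an inverse of norm $O(\eta^{-1})$, and \eqref{eq:schur} has an inverse of norm at most $(C_1\delta\eta)^{-1}$. The block inversion formula gives
$$
\|\IK^{-1}\|\lesssim(\delta\eta)^{-1}\le N^{-1}.
$$
We need a weighted version of this bound. Let
$$
\IS:=\operatorname{diag}\big(S,S,\tau^{-\frac12},\tau^{-\frac12}\big),\qquad\IK':=\begin{pmatrix}\mathbb F(L-E-i\tau+\sa+\sa^*)&0\\0&\tau\end{pmatrix},\qquad\mathbb B:=\IK-\IK'.
$$
Then $\|\IS\|^2\le\tau^{-1}$ and $\|\mathbb B\|\lesssim\tau$. Without the term $\sa+\sa^*$, the operator $\IS\IK'\IS$ is unitary. By \eqref{eq:freeNCK} and Lemma \ref{lem:chaos}, this term contributes at most $2\sigma(S\xi S)\le\frac12$ for large $N$. So $\mathbb J:=(\IS\IK'\IS)^{-1}$ has norm at most $2$. Applying the resolvent identity twice gives
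$$
(\IS\IK\IS)^{-1}=\mathbb J-\mathbb J\,\IS\mathbb B\IS\,\mathbb J+\mathbb J\,\IS\mathbb B\IK^{-1}\mathbb B\IS\,\mathbb J,
$$
which has norm $O(\tau/N)$. Hence the spectrum of $\IS\IK\IS$ is at distance at least $cN^{-\frac1{10}}$ from $0$, with a deterministic $c>0$.

\medskip

\noindent\textit{Step 4: back to the noise.} Write $\xi=\xi_{\rm lo}+\xi_{\rm hi}$, where $\xi_{\rm lo}$ contains the frequencies $|n|\le N^{\frac12}$. Consider the self-adjoint Gaussian matrix
$$
M:=\IS\,\IK_\nu\big(P(L-z+c_z+\xi_{\rm hi})P\big)\,\IS.
$$
There are $O(N^{\frac32})$ low modes, so $\sigma(S\xi_{\rm lo}S)\lesssim N^{\frac34}\tau^{-1}\le N^{-\frac14}$. By \eqref{eq:freeNCK} on the one hand, and by \eqref{eq:NCK}, \eqref{eq:red2} and Lemma \ref{lem:chaos} on the other,
\begin{equation}\label{eq:close}
\|M_\fr-\IS\IK\IS\|\lesssim N^{-\frac14},\qquad\|M-\IS\IK_\nu(F)\IS\|\prec N^{-\frac14}.
\end{equation}
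Neither difference depends on $\nu$. If $f$ has norm one and only frequencies $|n|>N^{\frac12}$, Lemma \ref{lem:sums} gives
$$
\|SfS\|_{\rm HS}^2=\sum_n|\widehat f(n)|^2\sum_kS_k^2S_{k+n}^2\lesssim N^{-\frac12}(\log N)^2.
$$
Thus $v(M)\lesssim N^{-\frac14}\log N$, while $\sigma(M)\le\sigma(S\xi S)\lesssim1$.

We apply Theorem \ref{thm:BBH} with $t=\log N$, for each $z$ and each $\nu\in N^{-1}\IN$ with $2C_1\delta\le\nu\le3$. The exceptional probabilities are summable. Almost surely, for large $N$, all eigenvalues of $M$ are therefore within $O(N^{-\frac18}(\log N)^2)$ of the spectrum of $M_\fr$. Since $\frac18>\frac1{10}$, Step 3 and \eqref{eq:close} show that $\IS\IK_\nu(F)\IS$ has no eigenvalue of modulus less than $\frac c2N^{-\frac1{10}}$. Changing $\nu$ by at most $N^{-1}$ changes this matrix by at most $N^{-1}$. It is thus invertible for all $\nu$ between $2C_1\delta$ and $2$, as required in Step 2.
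\end{proof}

\section{Strichartz inequalities without loss}

The rest of the argument on the torus is deterministic. We fix a realisation of the noise for which Theorems \ref{thm:H} and \ref{thm:res} hold.

\subsection{Comparison of the half-wave groups}

\begin{theorem}\label{thm:group}
For any $\beta\in(0,\frac12)$ and $t\in\IR$, we have
$$
\|e^{itA}-e^{itB}\|_{L^2\to L^2}\lesssim|t|^\beta.
$$
\end{theorem}

We first show that distant spectral subspaces of $A$ and $B$ are almost orthogonal. A dyadic interval of length $d\in\{1,2,4,\dots\}$ is an interval $[a,a+d)$ with $a\in\{0,d,2d,\dots\}$. We denote the spectral projectors by $\Pi_I^A$ and $\Pi_J^B$.

\begin{lemma}\label{lem:overlap}
If $I$ and $J$ are dyadic intervals of length $d$ at distance at least $d$, then
$$
\|\Pi_I^A\Pi_J^B\|\lesssim d^{-\beta}.
$$
\end{lemma}

\begin{proof}
We may assume that $d$ is large. The image of $I=[a,a+d)$ under $x\mapsto x^2-\mu$ is an interval with some centre $E'$ and half-length $\eta'=d(a+\frac d2)$. The image of $J$ is at distance at least $2\eta'$ from $E'$. Choose $z=E+i\eta$ with integer coordinates within distance $1$ of $E'+i\eta'/2$. For large $d$ we have $z\in\Lambda$ and $N\simeq a+d$, so $\eta/N\simeq d$. Moreover $|\lambda-z|\le1.2\eta'$ on the image of $I$, and $|\lambda-z|\ge1.9\eta'$ on the image of $J$. With $\Pi=\Pi_I^A\Pi_J^B$, we have
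$$
\Pi_I^A\big((H-z)^{-1}-(L-z)^{-1}\big)\Pi_J^B=(H-z)^{-1}\Pi-\Pi(L-z)^{-1}.
$$
The right-hand side has norm at least $(\frac1{1.2}-\frac1{1.9})\|\Pi\|/\eta'$. By Theorem \ref{thm:res}, the left-hand side has norm $O(d^{-\beta}/\eta')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
We may assume $|t|\le1$. The Whitney decomposition partitions $[0,\infty)^2$ into the following families of squares $I\times J$. The first family consists of the pairs of equal or adjacent dyadic intervals of length $1$. Then, for each dyadic $d\ge1$, there is the family of pairs of nonadjacent intervals of length $d$ whose parents are distinct and adjacent. Accordingly,
$$
e^{itA}-e^{itB}=\sum_{I\times J}\Pi_I^A(e^{itA}-e^{itB})\Pi_J^B,
$$
and the sum is finite when tested on vectors with bounded spectral supports. For $a\in I$, the summand is
$$
(e^{itA}-e^{ita})\Pi_I^A\Pi_J^B-\Pi_I^A\Pi_J^B(e^{itB}-e^{ita}),
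$$
whose norm is bounded by a multiple of $\min(1,|t|d)\|\Pi_I^A\Pi_J^B\|$. Within one family, each $I$ and each $J$ occurs at most three times. By orthogonality, the sum over a family has at most three times the norm of its largest term. Lemma \ref{lem:overlap} now gives
$$
\|e^{itA}-e^{itB}\|\lesssim|t|+\sum_{d\text{ dyadic}}\min(1,|t|d)\,d^{-\beta}\lesssim|t|^\beta.\qedhere
$$
\end{proof}

\subsection{Strichartz inequalities for the Anderson wave propagator}

\begin{theorem}\label{thm:Str}
Let $(p,q,s)$ be admissible. Then
$$
\|A^{-s}e^{itA}f\|_{L^p([0,1],L^q)}\lesssim\|f\|_{L^2}.
$$
Moreover, uniformly in $T\in(0,1]$,
\begin{equation}\label{eq:diff}
\|A^{-s}e^{itA}f-B^{-s}e^{itB}f\|_{L^p([0,T],L^q)}\lesssim T^{\frac1p}\|f\|_{L^2}.
\end{equation}
\end{theorem}

As in \cite{MZ}, we cut the time interval into pieces on which the free inequality applies. Theorem \ref{thm:group} allows us to do this at all scales at once, as in the embedding of $V^r$ into $U^p$ of Koch and Tataru \cite{KT}.

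\begin{proof}
By Theorem \ref{thm:flatStr}, it suffices to prove \eqref{eq:diff}. Let $\|f\|=1$, choose $\beta\in(\frac1p,\frac12)$ and set $g(t)=e^{-itB}e^{itA}f-f$. We have
$$
A^{-s}e^{itA}f-B^{-s}e^{itB}f=(A^{-s}-B^{-s})e^{itA}f+B^{-s}e^{itB}g(t).
$$
By Proposition \ref{prop:powers}, the first term is bounded in $L^q$ uniformly in time, so it contributes $O(T^{\frac1p})$. For the second, $g(0)=0$ and
$$
\|g(t)-g(t')\|=\big\|(e^{i(t-t')A}-e^{i(t-t')B})e^{it'A}f\big\|\lesssim|t-t'|^\beta.
$$
Define $g_j(t)=g(2^{-j}T\lfloor2^jt/T\rfloor)$ on $[0,T)$. Then $g_0=0$ and $g_j\to g$ uniformly with values in $L^2$. The difference $g_j-g_{j-1}$ is constant on each of $2^j$ intervals, with values of norm $O((2^{-j}T)^\beta)$. Applying Theorem \ref{thm:flatStr} on each interval and summing the $p$-th powers, we get
$$
\|B^{-s}e^{itB}(g_j-g_{j-1})(t)\|_{L^p([0,T],L^q)}\lesssim2^{\frac jp}(2^{-j}T)^\beta.
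$$
The sum over $j\ge1$ is $O(T^\beta)$, and $T^\beta\le T^{\frac1p}$.
\end{proof}

\section{Global well-posedness for the energy-critical equation}

\subsection{The equation on the torus}

Solutions and data are real-valued. Let $\CS(I):=L^5(I,L^{10})$ and
$$
\CN(u):=\mu u-u^5,\qquad\CI f(t):=\int_0^t\frac{\sin((t-t')A)}Af(t')\drm t'.
$$
Since $H=A^2-\mu$, the mild formulation of \eqref{eq:NLW} can be written as
\begin{equation}\label{eq:mild}
u=\operatorname{Re}\big(A^{-1}e^{itA}w_0\big)+\CI\CN(u),\qquad w_0:=Au_0-iu_1.
\end{equation}
The energy is
$$
\mathsf E(u):=\frac12\|\partial_tu\|^2+\frac12\langle u,Hu\rangle+\frac16\|u\|_{L^6}^6.
$$

\begin{theorem}\label{thm:GWP}
Almost surely, the following holds. For every $(u_0,u_1)\in\CQ\times L^2$, equation \eqref{eq:NLW} has a unique mild solution $u\in L^5_{\rm loc}(\IR,L^{10}(\IT^3))$. It satisfies $(u,\partial_tu)\in C(\IR,\CQ\times L^2)$ and its energy is conserved. The norms $\|u\|_{\CS([t,t+1])}$ are bounded uniformly in $t$, in terms of the energy and the noise. On every bounded time interval $I$, the map from the data to $(u,\partial_tu)\in C(I,\CQ\times L^2)$ is locally Lipschitz.
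\end{theorem}

We need a stability lemma of a standard type. By Theorem \ref{thm:Str} with $(p,q,s)=(5,10,1)$ and Minkowski's inequality, there is $C_2$ such that, for $T\le1$,
\begin{equation}\label{eq:inhom}
\|\CI f\|_{\CS([0,T])}\le C_2\|f\|_{L^1([0,T],L^2)}.
\end{equation}
Hölder's inequality gives
\begin{equation}\label{eq:lip}
\|\CN(u)-\CN(u')\|_{L^1(I,L^2)}\le\big(\mu|I|^{\frac45}+5\|u\|_{\CS(I)}^4+5\|u'\|_{\CS(I)}^4\big)\|u-u'\|_{\CS(I)}.
\end{equation}

\begin{lemma}\label{lem:stab}
For every $K>0$ there are $\epsilon_K,C_K>0$ with the following property. Let $T\le1$ and let $v,g\in\CS([0,T])$ satisfy
$$
\|v\|_{\CS([0,T])}\le K,\qquad\epsilon:=\|g+\CI\CN(v)-v\|_{\CS([0,T])}\le\epsilon_K.
$$
Then $u=g+\CI\CN(u)$ has a unique solution in $\CS([0,T])$, and $\|u-v\|_{\CS([0,T])}\le C_K\epsilon$.
\end{lemma}

\begin{proof}
Choose $\gamma>0$ with $C_2(\mu\gamma^{\frac45}+10(2\gamma)^4)\le\frac12$. Split $[0,T]$ into consecutive intervals $I_1,\dots,I_J$ with $|I_j|\le\gamma$ and $\|v\|_{\CS(I_j)}\le\gamma$, where $J$ is bounded in terms of $K$. We solve for $r=u-v$ the equation
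$$
r=\big(g+\CI\CN(v)-v\big)+\CI\big(\CN(v+r)-\CN(v)\big).
$$
Take $\epsilon_K$ so small that $2^J\epsilon_K\le\gamma$. Suppose that $r$ has been constructed on $I_i$ for $i<j$, with $\|r\|_{\CS(I_i)}\le2^i\epsilon$. By \eqref{eq:inhom} and \eqref{eq:lip}, the first term and the earlier intervals contribute at most
$$
\epsilon+\frac12\sum_{1\le i<j}2^i\epsilon=2^{j-1}\epsilon
$$
on $I_j$. The contribution of $I_j$ itself vanishes at $r=0$ and is $\frac12$-Lipschitz on the ball of radius $\gamma$ in $\CS(I_j)$. There is thus a fixed point of norm at most $2^j\epsilon$, which completes the induction. Uniqueness follows from \eqref{eq:inhom} and \eqref{eq:lip}, on a partition where both solutions have norm at most $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GWP}]
Suppose $\|w_0\|\le\rho$. Let $v$ be the solution of the flat equation with data $(B^{-1}Au_0,u_1)\in\CH^1\times L^2$. By Theorem \ref{thm:flatNLW}, $\|v\|_{\CS([0,1])}\le K$, with $K$ depending only on $\rho$. Since $\partial_t^2v+B^2v=\CN(v)$, we have
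$$
v(t)=\operatorname{Re}\big(B^{-1}e^{itB}w_0\big)+\int_0^t\operatorname{Im}\big(B^{-1}e^{i(t-t')B}\CN(v(t'))\big)\drm t'.
$$
This is \eqref{eq:mild} with $B$ in place of $A$ and the same $w_0$. Therefore \eqref{eq:diff} and Minkowski's inequality give
$$
\big\|\operatorname{Re}(A^{-1}e^{itA}w_0)+\CI\CN(v)-v\big\|_{\CS([0,T])}\lesssim T^{\frac15}(\rho+\mu K+K^5).
$$
The left-hand side is at most $\epsilon_K$ for some $T>0$ which depends only on $\rho$ and the noise. Lemma \ref{lem:stab} provides a unique solution $u$ on $[0,T]$, with $\|u\|_{\CS([0,T])}\le K+C_K\epsilon_K$.

Since $\CN(u)\in L^1([0,T],L^2)$, the function
\begin{equation}\label{eq:w}
w(t):=Au(t)-i\partial_tu(t)=e^{itA}w_0-i\int_0^te^{i(t-t')A}\CN(u(t'))\drm t'
\end{equation}
is continuous with values in $L^2$, and
$$
\|w(t)\|^2-\|w_0\|^2=2\int_0^t\langle\mu u-u^5,\partial_tu\rangle\drm t'.
$$
As $u\in C^1([0,T],L^2)$, it has a version which is absolutely continuous in $t$ for almost every $x$. Moreover $u^5\partial_tu$ is integrable in space-time. The right-hand side is thus the increment of $\mu\|u\|^2-\frac13\|u\|_{L^6}^6$, which means that $\mathsf E(u)$ is conserved. Consequently
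$$
\|w(t)\|^2=2\mathsf E(u)+\int\Big(\mu u^2-\frac13u^6\Big)\le2\mathsf E(u)+\mu^{\frac32}.
$$
We take the right-hand side as $\rho^2$ and iterate with the fixed step $T$. Together with time reversal, this gives the global solution and the uniform bound in $\CS([t,t+1])$.

Finally, apply Lemma \ref{lem:stab} on each step, with $v$ a given solution and $g$ the linear evolution of nearby data. By Theorem \ref{thm:Str}, this gives locally Lipschitz dependence in $\CS$. The dependence in the energy space then follows from \eqref{eq:lip} and \eqref{eq:w}.
\end{proof}

\begin{remark}
The defocusing nonlinearities $|u|^{\alpha-1}u$ with $1<\alpha<5$ are easier. One has $\||u|^\alpha\|_{L^1([0,T],L^2)}\le T^{1-\frac\alpha5}\|u\|_{\CS([0,T])}^\alpha$ and a similar bound for differences. Theorem \ref{thm:Str}, a direct contraction and the conservation of energy then give global well-posedness in $\CQ\times L^2$.
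\end{remark}

\subsection{The equation on the full space}

We pass to $\IR^3$ by finite speed of propagation, which was used for the cubic equation in \cite{Zac}. Let $\xi$ now be a white noise on $\IR^3$, and let $\mathsf C_\varepsilon(t)f+\mathsf S_\varepsilon(t)g$ be the solution of
$$
\partial_t^2u-\Delta u+(\xi_\varepsilon+c_\varepsilon)u=0
$$
with data $(f,g)$. These operators enlarge supports by at most $|t|$, and they act on $L^2_{\rm loc}$. For $a\in\mathbb Q^3$, let $\xi^a$ be the periodic extension of the restriction of $\xi$ to the unit cube centred at $a$. It is a white noise on $\IT^3$. We denote by $H^a$ and $\CQ^a$ the associated operator and form domain. Almost surely, the previous results hold for all $a$. We identify the ball $B(a,\frac12)$ with its image in the torus.

\begin{lemma}\label{lem:local}
Almost surely, for $|t|\le\frac1{10}$, the operators $\mathsf C_\varepsilon(t)$ and $\mathsf S_\varepsilon(t)$ converge strongly on $L^2_{\rm loc}$ along the sequence of Theorem \ref{thm:H}. The limits $\mathsf C(t)$ and $\mathsf S(t)$ enlarge supports by at most $|t|$. If $f\in L^2$ is supported in $B(a,\frac13)$, then
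$$
\mathsf C(t)f=\cos(t\sqrt{H^a})f,\qquad\mathsf S(t)f=\frac{\sin(t\sqrt{H^a})}{\sqrt{H^a}}f.
$$
For such $f$, the condition $f\in\CQ^a$ and the value of $\langle f,H^af\rangle$ do not depend on the choice of $a$.
\end{lemma}

\begin{proof}
The tempered distribution $\xi-\xi^a$ vanishes on $B(a,\frac12)$, and $\chi(\varepsilon D)$ is the convolution with a rescaled Schwartz function. Hence $V_\varepsilon:=\mathbf 1_{B(a,9/20)}(\xi_\varepsilon-\xi_\varepsilon^a)$ tends to $0$ uniformly. For $f$ as in the statement, finite speed of propagation identifies $\mathsf C_\varepsilon(t)f$ and $\mathsf S_\varepsilon(t)f$ with the corresponding waves on the torus for
$$
L+\xi_\varepsilon^a+c_\varepsilon+V_\varepsilon.
$$
These operators are uniformly bounded below and converge to $H^a$ in the resolvent sense. This proves the convergence and the two formulas. A partition of unity gives the convergence for general $f$, and the support property passes to the limit. Finally, by the spectral theorem,
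$$
\lim_{t\to0}2t^{-2}\langle f,f-\mathsf C(t)f\rangle
$$
equals $\langle f,H^af\rangle$ if $f\in\CQ^a$, and $+\infty$ otherwise.
\end{proof}

Let $\CQ_{\rm loc}$ be the space of functions $f$ such that $\varphi f\in\CQ^a$ for all $a$ and all $\varphi\in C_c^\infty(B(a,\frac13))$, with the corresponding seminorms. By the lemma and a partition of unity, membership and continuity in $\CQ_{\rm loc}$ can be checked near each point with any one nearby $a$. We call $u$ a mild solution of \eqref{eq:NLW} on $\IR^3$ if $(u,\partial_tu)$ is continuous with values in $\CQ_{\rm loc}\times L^2_{\rm loc}$, if $u\in L^5_{\rm loc}L^{10}_{\rm loc}$, and if
\begin{equation}\label{eq:mildR3}
u(t)=\mathsf C(t-t_0)u(t_0)+\mathsf S(t-t_0)\partial_tu(t_0)-\int_{t_0}^t\mathsf S(t-t')u(t')^5\drm t'
\end{equation}
whenever $|t-t_0|\le\frac1{20}$.

\begin{theorem}\label{thm:R3}
Almost surely, for every $(u_0,u_1)\in\CQ_{\rm loc}\times L^2_{\rm loc}(\IR^3)$, equation \eqref{eq:NLW} has a unique mild solution on $\IR\times\IR^3$.
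\end{theorem}

\begin{proof}
Let $\mathcal K$ be a solid light cone with base at time $t_0$ and height at most $\frac1{10}$. Suppose that $u$ and $u'$ lie in $L^5L^{10}$ on $\mathcal K$ and satisfy \eqref{eq:mildR3} there with the same data. Then
$$
\mathbf 1_{\mathcal K}(u-u')=-\mathbf 1_{\mathcal K}\int_{t_0}^t\mathsf S(t-t')\big[\mathbf 1_{\mathcal K}(u^5-u'^5)\big](t')\drm t'.
$$
By Lemma \ref{lem:local}, we may replace $\mathsf S$ by the sine propagator of some $H^a$. That propagator satisfies \eqref{eq:inhom} with another constant, by Duhamel's formula for the bounded perturbation $\mu$. The uniqueness argument of Lemma \ref{lem:stab} then gives $u=u'$ in $\mathcal K$. In particular, mild solutions are unique.

For existence, choose $\varphi_a\in C_c^\infty(B(a,\frac13))$ equal to $1$ on $B(a,\frac3{10})$. Let $u^a$ be the solution on the torus given by Theorem \ref{thm:GWP} for $H^a$ and the data $(\varphi_au_0,\varphi_au_1)$. It satisfies \eqref{eq:mildR3}, with $t_0=0$ and data $(u_0,u_1)$, in the region
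$$
|x-a|+|t|<\tfrac3{10},\qquad|t|\le\tfrac1{10}.
$$
By uniqueness in cones, the functions $u^a$ agree on the intersections of these regions. They define a function $u$ on $[-\frac1{10},\frac1{10}]\times\IR^3$ with the required regularity. For $|t-t_0|\le\frac1{20}$, formula \eqref{eq:mildR3} near a point $x$ only involves the region of some $a$ close to $x$, so it holds for $u$.

The length of this time interval does not depend on the data. We may therefore restart at each multiple of $\frac1{10}$. Consecutive solutions agree on their overlap by uniqueness, and they define a global solution.
\end{proof}

\end{document}
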